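\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\sF}{\mathsf{F}}
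\newcommand{\sR}{\mathsf{R}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hc}{hc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[Discrete extensions and flow lines]
{Discrete extensions for Soergel bimodules\\ and flow lines on a symplectic partial resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary Weyl group $W$, we determine which simple transitive $2$-representations of Soergel bimodules can be joined by an edge in the diagram of a finitary $2$-representation. We show that the two-sided cells of $W$ label the $\C^\times$-fixed points of a partial resolution of $(\mathfrak h\oplus\mathfrak h^*)/W$, and that the edges correspond to the pairs of fixed points joined by an orbit.
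\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

The theory of finitary $2$-representations, started in \cite{MM1}, has a weak Jordan-H\"older theorem whose composition factors are the simple transitive $2$-representations, see \cite{MM5}. Its central example is the $2$-category $\cS$ of Soergel bimodules for a Weyl group $W$. For $\cS$, the composition factors were classified in \cite{MMMTZ}, after earlier work in \cite{MM5,KMMZ}.

The next problem is to understand how these factors can be glued together. For this purpose, Chan and Mazorchuk \cite{CM} introduced the diagram of a $2$-representation and the sets $\mathrm{Dext}$ of discrete extensions. The pairs of simple transitive $2$-representations which can occur at the ends of an edge of a diagram form an analogue of the Gabriel quiver. Vanishing results were obtained in \cite{CM} and \cite[Lemma~2]{MMM}. On the other hand, \cite{CM} contains a ``hidden'' extension in type $A_2$, between cells which are not neighbors. The survey \cite{Ma} asks for the discrete extensions of $\cS$ in type $A$.

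In this paper we determine the quiver for all Weyl groups. The answer is geometric. Let $\mathfrak h$ be the reflection representation of $W$ and $V=\mathfrak h\oplus\mathfrak h^*$. Write $\C[V]=\C[x,y]$, where $x$ and $y$ are the coordinates on the two summands. For a reflection $s$, let $I_s$ be the ideal of the subspace $V^s$. Set
\[
A_k=\Big\{f\in\bigcap_s I_s^k\,:\,w(f)=\sgn(w)^kf\text{ for all }w\in W\Big\},\qquad
\fX=\mathrm{Proj}\bigoplus_{k\geq0}A_k .
\]
This partial resolution of $V/W$ is the symbolic blow-up studied by Kivinen \cite{Ki}. In type $A$ it is, by \cite{Ha}, the Hilbert scheme of points in the plane with center of mass zero. In the other types it is singular.

The torus $\bbS=\C^\times$ acts on $\fX$ through the grading $\deg y=1$, $\deg x=-1$. If $p$ is a fixed point and $f\in A_k$, with $k>0$, is homogeneous of degree $d$ and non-zero at $p$, we set $\wt(p)=d/k$. Let $\mathbf a$ be Lusztig's $\mathbf a$-function.

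\begin{theorem}\label{thm1}
The two-sided cells of $W$ are in bijection with the $\bbS$-fixed points of $\fX$. The bijection $\cJ\mapsto p_{\cJ}$ constructed in Section~\ref{s6} satisfies $\wt(p_{\cJ})=\mathbf a(w_0\cJ)-\mathbf a(\cJ)$.
\end{theorem}

The existence of such a bijection is the first part of \cite[Conjecture~6.4]{Ki}, which refines a conjecture of Bonnaf\'e and is proved in \cite{Ki} for types $A$, $B$ and $C$. Our main result is the following.

\begin{theorem}\label{thm2}
Let $\bN$ and $\bK$ be simple transitive $2$-representations of $\cS$ with apexes $\cI$ and $\cJ$, respectively. The following conditions are equivalent.
\begin{enumerate}[$($a$)$]
\item\label{thm2.a} The diagram of some finitary $2$-representation has an edge going from a vertex with simple transitive subquotient $\bN$ down to a vertex with simple transitive subquotient $\bK$.
\item\label{thm2.b} We have $\mathrm{Dext}(\widetilde\bN,\bK)\neq\varnothing$, for some transitive $2$-representation $\widetilde\bN$ with simple transitive quotient $\bN$.
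\item\label{thm2.c} We have $\cI<\cJ$, and some $\bbS$-orbit in $\fX$ has the limits $p_{\cI}$ and $p_{\cJ}$.
\end{enumerate}
\end{theorem}

It follows that the quiver is self-dual under $\cJ\mapsto w_0\cJ$, and that the hidden extension of \cite{CM} has an analogue in every Weyl type. We also deduce that the orbits in $\fX$ generate the two-sided Kazhdan-Lusztig order. The theorem concerns the existence of edges: we do not list their decorations, nor decide when one can take $\widetilde\bN=\bN$.

The proof has three steps. We first detect edges in the stable category of $\bK$, in the spirit of the Busby invariant of an extension of operator algebras. Character sheaves then transfer the problem to modules over $\C[V]\rtimes W$. Finally, Losev's Procesi sheaf \cite{Lo} localizes these modules on $\fX$. A link between Soergel bimodules and Hilbert schemes was proposed in \cite{GNR} and approached through character sheaves in \cite{HL}. Our triangularity statement, Proposition~\ref{prop-tri}, is modelled on results for smooth resolutions in \cite{Ha,BF}.

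The paper is organized as follows. Section~\ref{s2} contains preliminaries. The three steps above occupy Sections~\ref{s3}, \ref{s4} and \ref{s5}. Theorem~\ref{thm1} is proved in Section~\ref{s6} and Theorem~\ref{thm2} in Section~\ref{s7}. Section~\ref{s8} gives consequences and an example.

\section{Soergel bimodules and their $2$-representations}\label{s2}

\subsection{Basic notation}\label{s2.1}

We work over $\C$ and use the terminology of \cite{CM}. In particular, $\cS$ is defined over the coinvariant algebra $\mathtt C$, and $2$-representations are ungraded. The indecomposable $1$-morphisms of $\cS$ are $\theta_w$, for $w\in W$, and $\theta_w$ is biadjoint to $\theta_{w^{-1}}$. We set $r=\dim\mathfrak h$.

In a triangulated category, $\thick(-)$ denotes the closure under shifts, cones and summands, and $\Hom^*$ denotes the sum of the morphism spaces of all degrees. We will use a form of the well-known ghost lemma.

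\begin{lemma}\label{lem-ghost}
Let $\sF:\mathcal A\to\mathcal B$ be an exact functor between triangulated categories, with right adjoint $\sR$. Let $\mathcal T\subset\mathcal A$ be thick and stable under $\sR\sF$. Then $\mathcal T\cap\thick(\sR\mathcal B)\subset\thick(\sR\sF\mathcal T)$.
\end{lemma}

\begin{proof}
Take $M_0$ in the intersection, and define $M_j\in\mathcal T$ by triangles $M_{j+1}\to M_j\to\sR\sF M_j$. A morphism from $M_j$ to an object of $\sR\mathcal B$ factors through the unit, so it vanishes on $M_{j+1}$. By induction, a morphism from $M_0$ to a $k$-fold extension of such objects vanishes on $M_k$. Hence $M_k\to M_0$ is zero for large $k$. Thus $M_0$ is a summand of its cone, which is an iterated extension of the $\sR\sF M_j$.
\end{proof}

\subsection{Combinatorics}\label{s2.2}

By a cell we mean a two-sided cell. Cells are ordered so that the cell of the identity is the minimum. The letter $\Sigma$ always denotes a lower set of cells, and $U$ an upper set. Each irreducible representation $E$ of $W$ belongs to the family of a cell, with the trivial representation in the minimal cell. We write $w\in\Sigma$, $E\in\Sigma$, $w\leq\cJ$ and so on, with the obvious meaning.

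Set $\omega(E)=\sum_s\mathrm{tr}(s,E)/\dim E$, where $s$ runs through all reflections. If $E\in\cJ$, then $E\otimes\sgn\in w_0\cJ$ and
\[
\omega(E)=\mathbf a(w_0\cJ)-\mathbf a(\cJ)=:\omega(\cJ),
\]
see \cite[Chapter~20]{Lu2}. Since $\mathbf a$ is strictly increasing and multiplication by $w_0$ reverses the order, $\omega$ is strictly decreasing on cells.

\subsection{Simple transitive $2$-representations}\label{s2.3}

Let $\bK$ be simple transitive with apex $\cJ$, and let $\overline\bK$ be its abelianization. By \cite[Theorem~2]{KMMZ}, the object $\theta_vY$ is projective, for all $v\in\cJ$ and $Y\in\overline\bK$. By transitivity and adjunction, the $\theta_v$ with $v\in\cJ$ do not all annihilate a non-zero $Y$. Taking $Y$ injective, we see that all projective objects are injective.

The stable category $\St(\bK)$ of $\overline\bK$ is thus the quotient of $D^b(\overline\bK)$ by the perfect complexes. It carries an action of $\cS$, in which $\theta_v$ acts as zero unless $v<\cJ$.

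By the main theorem of \cite{MMMTZ}, in its ungraded form, the $2$-category of simple transitive $2$-representations with apex $\cJ$ is biequivalent to that of indecomposable semi-simple module categories over a fusion category. Two such module categories admit a non-zero module functor, and the unit of its adjunction splits. This gives the following fact.

\begin{lemma}\label{lem-morita}
If $\bK$ and $\bK'$ are simple transitive with the same apex, then there are morphisms $\Phi:\bK\to\bK'$ and $\Phi':\bK'\to\bK$ such that the identity is a summand of $\Phi'\Phi$.
\end{lemma}

\subsection{Category $\cO$}\label{s2.4}

The $2$-category $\cS$ acts by projective functors on the principal block $\cO$ of the BGG category, see \cite{So} and \cite[Subsection~7.1]{MM1}. Denote the simple objects by $L_w$ and their projective covers by $P_w=\theta_wP_e$. If $\theta_uL_w\neq0$, then $u\leq w$ in the two-sided order. Moreover, $\theta_{w^{-1}}L_w\neq0$. The tilting modules $\theta_wL_{w_0}$ generate $\cD=D^b(\cO)$.

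Let $\cO_\Sigma$ be the Serre subcategory generated by the $L_w$ with $w\in\Sigma$, and set
\[
\cD_\Sigma=\thick(L_w:w\in\Sigma),\qquad
\cD^U=\thick(P_u:u\in U)=\thick(\theta_u\cD:u\in U).
\]
These subcategories are $\cS$-stable, and $\cD_\Sigma$ consists of the objects annihilated by all $\theta_u$ with $u\notin\Sigma$. The category $\cD^U$ also contains the injective envelopes of the $L_u$, for $u\in U$. Minimal resolutions now show that, for complementary $\Sigma$ and $U$, each of $\cD_\Sigma$ and $\cD^U$ is both the left and the right orthogonal of the other. For arbitrary $\Sigma$ and $U$, Lemma~\ref{lem-ghost}, applied to the self-adjoint functor $\bigoplus_{u\in U}\theta_u$, gives
\begin{equation}\label{eq1}
\cD^U\cap\cD_\Sigma=\thick(\theta_uL_w:u\in U,\ w\in\Sigma).
\end{equation}

\section{Discrete extensions and stable categories}\label{s3}

\subsection{A criterion for an edge}\label{s3.1}

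We say that $Y\in\St(\bK)$ has {\em apex} $\cI$ if $\theta_uY=0$ for all $u\not\leq\cI$, while $\theta_vY\neq0$ for some $v\in\cI$. This forces $\cI<\cJ$.

\begin{proposition}\label{prop-edge}
Each of the conditions \eqref{thm2.a} and \eqref{thm2.b} of Theorem~\ref{thm2} holds if and only if $\St(\bK)$ has an object with apex $\cI$. The latter condition depends only on $\cI$ and $\cJ$.
\end{proposition}

\begin{proof}
The morphisms in Lemma~\ref{lem-morita} induce $\cS$-linear functors between the stable categories. This proves the last claim. Clearly, \eqref{thm2.b} implies \eqref{thm2.a}.

Assume \eqref{thm2.a}. Passing to a subquotient, we get a short exact sequence $0\to\widetilde\bK\to\bM\to\widetilde\bN\to0$ whose ends are transitive with simple quotients $\bK$ and $\bN$. There is an indecomposable $X\in\bM$ outside $\widetilde\bK$ such that some $\theta_wX$ has a non-zero summand in $\widetilde\bK$.

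Let $\mathfrak m$ be the maximal ideal of $\widetilde\bK$. Let $\mathfrak i$ consist of the morphisms $f$ in $\bM$ such that $hfg\in\mathfrak m$ whenever $g$ starts in $\widetilde\bK$ and $h$ ends in $\widetilde\bK$. By adjunction, $\mathfrak i$ is an $\cS$-stable ideal. The quotient $\bM/\mathfrak i$ contains $\bK$ as a full $2$-subrepresentation, and $X$ is non-zero in it.

Let $P$ be an additive generator of $\bK$. In $\bM/\mathfrak i$, set $Y=\Hom(P,X)$ and $Y'=\Hom(X,P)$. By the definition of $\mathfrak i$, the composition $Y'\times Y\to\End(P)$ is non-zero and non-degenerate on both sides. As $\End(P)$ is self-injective, comparison of lengths gives $Y'=\Hom_{\End(P)}(Y,\End(P))$. A projective summand of $Y$ would therefore give a summand of $X$ lying in $\bK$. Hence $Y\neq0$ in $\St(\bK)$.

By adjunction, $\Hom(P,-)$ is $\cS$-linear. It induces a morphism $\widetilde\bN\to\St(\bK)$ sending $X$ to $Y$. In $\widetilde\bN$, the object $X$ is annihilated by $\theta_u$ for $u\not\leq\cI$, and is a summand of $\bigoplus_{v\in\cI}\theta_vX$. Thus $Y$ has apex $\cI$.

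Conversely, let $Y\in\St(\bK)$ have apex $\cI$. The additive closure of the $\theta_vY$, for $v\in\cI$, is a non-zero finitary $2$-representation. Choose a transitive $2$-subrepresentation $\bN_1$ in it. By adjunction, its apex is $\cI$. Let $\bN_2$ be its simple transitive quotient and $\bM_1\subset\overline\bK$ its full preimage. Lemma~\ref{lem-morita} gives a morphism $\Phi:\bN\to\bN_2$ which annihilates no non-zero object.

Let $\bM$ be the fiber product of $\bN$ and $\bM_1$ over $\bN_2$. Its objects are triples $(X,Y,\varphi)$, where $X\in\bN$, $Y\in\bM_1$ and $\varphi:\Phi X\to Y$ is an isomorphism in $\bN_2$. The projection $\bM\to\bN$ is full and dense, since $\bM_1\to\bN_2$ is. If $Y$ has no projective summands, then every endomorphism of $Y$ which vanishes in $\bN_2$ is radical.

Consequently, $\bM$ is finitary. Its indecomposable objects are those of $\bK$, with $X=0$, together with one lift of each indecomposable object of $\bN$. The quotient of $\bM$ by $\bK$ is thus transitive with simple quotient $\bN$. For $v\in\cJ$, we have $\theta_v(X,Y,\varphi)=(0,\theta_vY,0)\in\bK$. If $X\neq0$, this is non-zero for some $v$. This proves \eqref{thm2.b}.
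\end{proof}

\subsection{From category $\cO$ to stable categories}\label{s3.2}

By Soergel's theory, evaluation at $P_e$ identifies the projective objects of $\cO$ with the quotient of the principal $2$-representation by the ideal generated by $\mathtt C_+\subset\End(\theta_e)$. Let $Y$ be an object of an abelian $2$-representation on which $\mathtt C_+$ acts as zero, for example a simple object. Then $\theta P_e\mapsto\theta Y$ extends to an exact $\cS$-linear functor $\Psi_Y$ from $\cD$ to the corresponding bounded derived category.

Fix a cell $\cJ$. Let $Q$ be the largest quotient of $P_e$ in $\cO_{\leq\cJ}$, and set
\[
\cN_{\cJ}=\thick(\cD^{\geq\cJ},\cD_{\not\geq\cJ}).
\]

\begin{lemma}\label{lem-psi}
Below, $\bK$ is simple transitive with apex $\cJ$, and $L\in\overline\bK$ is simple.
\begin{enumerate}[$($i$)$]
\item\label{psi.1} The functor $\Psi_L$ annihilates $\cD_{\not\geq\cJ}$ and maps $\cD^U$ to $\thick(\theta_u\overline\bK:u\in U)$. In particular, it maps $\cN_{\cJ}$ to perfect complexes.
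\item\label{psi.2} The object $L$ is a summand of $\Psi_L(Q)$.
\item\label{psi.3} If $X\in\cD_{\leq\cJ}$ is not in $\cN_{\cJ}$, then $\Psi_L(X)$ is not perfect, for some $\bK$ and $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim~\eqref{psi.1} follows from $\cS$-linearity and Subsection~\ref{s2.3}.

The module $Q$ is the cokernel of a map from a sum of $P_u$, with $u\not\leq\cJ$, to $P_e$. Since $\theta_uL=0$ for such $u$, the composition $L=\Psi_L(P_e)\to\Psi_L(Q)\to H^0\Psi_L(Q)$ is an isomorphism. This proves \eqref{psi.2}.

For \eqref{psi.3}, consider the natural transformation $\eta:\mathrm{Id}=\Psi_{P_e}\to\Psi_Q$ of endofunctors of $\cD$. By adjunction, $\theta Q$ is the largest quotient of $\theta P_e$ in $\cO_{\leq\cJ}$. Hence $H^0\Psi_Q(M)=M$ for $M\in\cO_{\leq\cJ}$, so $\eta_M$ is a split monomorphism. Being $\cS$-linear, $\Psi_Q$ acts on $\cD/\cN_{\cJ}$.

If $\Psi_Q(X)$ were zero in this quotient, naturality of $\eta$ would give $\Hom^*(X,M)=0$ there, for all $M\in\cO_{\leq\cJ}$. Then $X$ would be zero as well. Thus $\Psi_{L_w}(X)\notin\cN_{\cJ}$, for some composition factor $L_w$ of $Q$. Necessarily $w\in\cJ$.

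Let $\bK$ be the cell $2$-representation associated to $w$. Its realization as a subquotient of $\cO$, see \cite[Subsection~7.1]{MM1}, gives an exact $\cS$-linear functor $\overline\bK\to\cO/\cO_{\not\geq\cJ}$ sending a simple object $L$ to $L_w$. The induced functor $D^b(\overline\bK)\to\cD/\cN_{\cJ}$ annihilates perfect complexes and sends $\Psi_L(X)$ to $\Psi_{L_w}(X)\neq0$.
\end{proof}

\section{Character sheaves}\label{s4}

\subsection{Recollections}\label{s4.1}

Let $G$ be a simply connected semi-simple group with Weyl group $W$, and let $B$ be a Borel subgroup with unipotent radical $B_u$. All derived categories of sheaves in this section are bounded and constructible. We identify $\cD$ with $D(B_u\backslash G/B)$, see \cite{BGS}. The rigid monoidal category $D(B\backslash G/B)$ acts on it from the right by convolution $*$. We have the forgetful functor $\mathrm{For}:D(B\backslash G/B)\to\cD$ and its right adjoint $\mathrm{Av}$.

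We index the simple perverse sheaves $\IC_w$ so that $\mathrm{For}(\IC_w)=L_w$. The unit is then $\mathbf 1=\IC_{w_0}$. Up to shift, the summands of the various $\IC_a*\IC_w*\IC_b$ are exactly the $\IC_v$ with $v\leq w$. By the projection formula, $\mathrm{Av}(L_w)\in\thick(\IC_w)$.

Write $G/G$ for the adjoint quotient stack. The correspondence
\[
B\backslash G/B\xleftarrow{\ \alpha\ }G/_{\mathrm{ad}}B\xrightarrow{\ \beta\ }G/G
\]
defines the functor $\hc=\alpha_!\beta^*$ and its right adjoint $\ch=\beta_*\alpha^!$. If $\delta$ is the skyscraper sheaf at $1\in G$, then $\hc(\delta)=\mathbf 1$. We use the following known results.

\begin{enumerate}[$($C1$)$]
\item Each $\ch(\IC_w)$ is a sum of shifts of simple perverse sheaves, the unipotent character sheaves. Every such sheaf $S$ has a cell $\cJ(S)$. It occurs in $\ch(\IC_w)$ only if $\cJ(S)\leq w$, and $\hc(S)\in\thick(\IC_w:w\leq\cJ(S))$. See \cite[Section~16]{Lu1} and \cite{Lu3}.
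\item Up to shift, $\ch(\mathbf 1)$ is the Grothendieck-Springer sheaf $\mathcal G=\bigoplus_EE\otimes S_E$, where $S_{\mathrm{triv}}$ is constant. The cell of $S_E$ is the cell of $E$. See \cite[Sections~14 and~23]{Lu1}.
\item There are isomorphisms $\hc(M)*Y\cong Y*\hc(M)$, natural in $M$ and $Y$. See \cite{Lu3}.
\item The other unipotent character sheaves are left and right orthogonal to $\mathcal G$. The dg algebra $\mathrm{REnd}(\mathcal G)$ is formal. Its cohomology is $(\C[y]\otimes\bigwedge\mathfrak h^*)\rtimes W$, where $\C[y]=\End^*(\mathbf 1)$ is generated in degree two and the exterior algebra in degree one. See \cite{Li}, and also \cite{HL}.
\end{enumerate}

Let $\Lambda=\C[x,y]\rtimes W$, regarded as a dg algebra with $x$ in degree zero, $y$ in degree two and zero differential. For a representation $E$ of $W$, we have the $\Lambda$-modules
\[
\Delta(E)=\C[y]\otimes E\qquad\text{and}\qquad\Delta^-(E)=\C[x]\otimes E,
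\]
on which $x$, respectively $y$, acts as zero. We also regard $E$ itself as a $\Lambda$-module.

The Koszul resolution shows that $\mathrm{REnd}(\Delta(\C W))$ is formal, with the cohomology in (C4). We may therefore identify $\thick(\mathcal G)$ with $\thick(\Delta(\C W))$, so that $S_E$ corresponds to $\Delta(E)$. Let $\cE$ be the subcategory of those objects $M$ for which $\Hom^*(\mathcal G,M)$ is finite dimensional. Since $\det V$ is the trivial representation, the Serre functor of $\cE$ is a shift. In particular, left and right orthogonality in $\cE$ coincide.

\subsection{An adjoint pair}\label{s4.2}

Let $\sF:\thick(\mathcal G)\to\cD$ be the restriction of $\mathrm{For}\circ\hc$. Its right adjoint $\sR$ is the summand of $\ch\circ\mathrm{Av}$ lying in $\thick(\mathcal G)$, which exists by (C4). As $\Hom^*(\mathcal G,\sR X)=\Hom^*(\sF\mathcal G,X)$ is finite dimensional, $\sR$ takes values in $\cE$. Set
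\[
\cE_\Sigma=\{M\in\cE:\sF M\in\cD_\Sigma\},\qquad\cE^U=\{M\in\cE:\sF M\in\cD^U\}.
\]

\begin{proposition}\label{prop-adj}
{\hspace{2mm}}
\begin{enumerate}[$($i$)$]
\item\label{adj.1} We have $\cE=\thick(\sR\cD)=\thick(\C W)$, and $L_{w_0}$ is a summand of $\sF\sR L_{w_0}$.
\item\label{adj.2} We have $\cE^U\cap\cE_\Sigma=\thick(\sR(\cD^U\cap\cD_\Sigma))$, for all $U$ and $\Sigma$.
\item\label{adj.3} We have $\cE_\Sigma=\cE\cap\thick(\Delta(E):E\in\Sigma)$.
\item\label{adj.4} For complementary $U$ and $\Sigma$, each of $\cE^U$ and $\cE_\Sigma$ is the orthogonal of the other.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal K\in D(BG)$ be the tensor product of the cones of the generators of $H^*(BG)=\C[y]^W$. These generators act nilpotently on any $M\in\cE$, as $\End^*(M)$ is finite dimensional. Hence
\[
M\in\thick(M\otimes\mathcal K)\subset\thick(\mathcal G\otimes\mathcal K)=\thick(\ch(\mathbf 1\otimes\mathcal K)).
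\]
By \cite{BL}, $D(BB)$ is the category of perfect dg modules over $\C[y]$. In it, $\mathbf 1\otimes\mathcal K$ has finite dimensional cohomology, while $\mathrm{Av}(L_{w_0})$ is the trivial module. Thus $M\in\thick(\sR L_{w_0})$. The same argument with the central subalgebra $\C[y]^W\subset\Lambda$ gives $M\in\thick(\C W)$. The counit splits at $L_{w_0}=\mathrm{For}(\hc(\delta))$, and $\ch(\mathrm{Av}(L_{w_0}))=\sR L_{w_0}$. This proves \eqref{adj.1}.

By (C1) and (C2), the functor $\sR$ maps $\cD_\Sigma$ to $\thick(\Delta(E):E\in\Sigma)$, and $\sF$ maps the latter back to $\cD_\Sigma$. In particular, $\sR\cD_\Sigma\subset\cE_\Sigma$. For $X\in\cD^U$ and $w\notin U$, we get $\Hom^*(\sR L_w,\sR X)=\Hom^*(\sF\sR L_w,X)=0$. By symmetry of orthogonality, $\Hom^*(\sF\sR X,L_w)=0$. Thus $\sR\cD^U\subset\cE^U$.

Now \eqref{adj.2} follows from \eqref{adj.1} and Lemma~\ref{lem-ghost}, and it implies \eqref{adj.3}. Claim~\eqref{adj.4} follows by adjunction from \eqref{adj.2} and the corresponding fact for $\cD$.
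\end{proof}

\section{Localization on the partial resolution}\label{s5}

\subsection{The Procesi sheaf}\label{s5.1}

Let $\bbT=(\C^\times)^2$ scale $x$ and $y$ independently, and let $\bbG\subset\bbT$ be the factor scaling $y$. Let $\fZ\subset\fX$ be the fiber over $0\in V/W$. It consists of the points having both limits under $\bbS$.

We recall some facts from \cite[Sections~2 and~4]{Lo}. Let $\fY\to V/W$ be a $\mathbb Q$-factorial terminalization. It is semi-small. The variety $\fY$ is Cohen-Macaulay, has trivial canonical sheaf, and its singular locus has codimension at least four. There is a Procesi sheaf on $\fY$, equivariant for dilations, whose endomorphism sheaf $\sA$ has the following properties:
\begin{itemize}
\item $\sA$ is maximal Cohen-Macaulay;
\item $H^0(\sA)=\Lambda$ as a graded $\C[V]^W$-algebra, and $H^i(\sA)=0$ for $i>0$;
\item $R\Gamma:D^b(\sA\text{-}\mathrm{mod})\to D^b(\Lambda\text{-}\mathrm{mod})$ is an equivalence.
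\end{itemize}
Here and in Subsection~\ref{s5.2}, $\Lambda$ is an ordinary algebra. We identify objects along this equivalence.

The exceptional divisors correspond to the conjugacy classes of reflections. Let $C_s\cong\mathbb P^1$ be the fiber over a general point of $V^s$. The movable cone consists of the classes with non-negative degrees on all $C_s$, and it is covered by the nef cones of the terminalizations \cite{Na}. We choose $\fY$ so that the class of degree one on every $C_s$ is nef, and hence semi-ample.

Let $e_\varepsilon\in\C W$ be the idempotent of a linear character $\varepsilon$, with $e=e_{\mathrm{triv}}$ and $e_-=e_{\sgn}$. Near a general point of $V^s$, the completed projective modules $\Lambda e$ and $\Lambda e_\varepsilon$ are isomorphic if and only if $\varepsilon(s)=1$. So $e_\varepsilon\sA e$ has degree zero on $C_s$ exactly in this case. Otherwise it has degree $\pm1$, as $H^1(\sA)=0$. After twisting by an automorphism $w\mapsto\varepsilon(w)w$ of $\Lambda$, we may assume that $\sL_1=e_-\sA e$ has degree one on each $C_s$.

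Then $\sA e$ is generated in codimension one by its global sections $\C[V]$, and $\sA=\mathcal End(\sA e)$. The space of sections of the $k$-th reflexive power of $\sL_1$ is $A_k$. Fix $m>0$ such that the $m$-th reflexive power $\sL$ is a globally generated line bundle. We obtain a projective morphism $\pi:\fY\to\fX$ with connected fibers. The {\em support in $\fX$} of a complex of $\sA$-modules is the image of its support under $\pi$.

\subsection{Triangularity}\label{s5.2}

Let $\widetilde\fY\to\mathrm{Spec}\,\C[t]$ be the restriction of the universal Poisson deformation of $\fY$ to a generic line, see \cite[Subsection~2.2]{Lo}. It has a contracting $\C^\times$-action with $\deg t=2$. Its affinization map is projective and is an isomorphism over $t\neq0$, so this map is small.

We deform $\sA$ by the method of \cite{Lo}. Let $j$ be the inclusion of the smooth locus of $\fY$. By depth, $R^1j_*j^*\sA=0$ and $H^i(j^*\sA)=0$ for $i=1,2$. Hence the vector bundle $j^*\sA e$ extends equivariantly to all infinitesimal neighborhoods, and the direct images of the endomorphism sheaves are flat deformations of $\sA$. The contracting action algebraizes them to a maximal Cohen-Macaulay sheaf of algebras $\widetilde\sA$ on $\widetilde\fY$. On the smooth locus, it is the endomorphism sheaf of the vector bundle $\widetilde\sA e$.

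The algebra $H=\Gamma(\widetilde\sA)$ is a graded flat deformation of $\Lambda$ and is finite over its center $\C[\widetilde\fY]$. By \cite[Theorem~1.3]{EG}, it is a rational Cherednik algebra, and finiteness over the center forces the quantization parameter to vanish. In particular, $H$ contains $\C[x]$ and $\C[y]$, their invariants are central, and $[x,y]\subset t\,\C W$. So $\bbT$ acts on $H$, and $\bbS$ fixes $t$. By smallness and reflexivity, $\bbT$ acts on $\widetilde\fY$ and $\widetilde\sA$, and hence on $\sA$.

Let $\widetilde\sL$ be the $m$-th reflexive power of $\widetilde\sL_1=e_-\widetilde\sA e$. Its first higher direct image from the smooth locus is coherent. Multiplication by $t$ is surjective on it, since $R^1j_*j^*\sL=0$, so it vanishes. Therefore $\widetilde\sL$ is a line bundle extending $\sL$. Kawamata-Viehweg vanishing gives $H^1(\sL^k)=0$ for $k\geq0$, so all sections of $\sL^k$ lift to $\widetilde\fY$.

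\begin{proposition}\label{prop-tri}
Let $E$ be irreducible and let $p\in\fX$ be fixed by $\bbS$.
\begin{enumerate}[$($i$)$]
\item\label{tri.1} If $p$ lies in the support of $\Delta(E)$, then $\wt(p)\geq\omega(E)$. For each $E$, equality holds for at most one such $p$.
\item\label{tri.2} If $p$ lies in the support of $\Delta^-(E)$, then $\wt(p)\leq-\omega(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry of the argument, it suffices to prove \eqref{tri.1}. The Verma module $H\otimes_{\C[x]\rtimes W}E$ has a projective Koszul resolution of length $r$. Tensor it with $\widetilde\sA$, and let $Z\subset\widetilde\fY$ be the support of the resulting complex. Then $Z\cap\fY$ is the support of $\Delta(E)$.

The terms of the complex are maximal Cohen-Macaulay. By the acyclicity lemma, each component of $Z$ has codimension at most $r$, that is, dimension at least $r+1$. On the other hand, $Z\cap\fY$ lies over $\{x=0\}$. This locus meets a stratum of $V/W$ of dimension $2d$ in dimension $d$, and the fibers over that stratum have dimension at most $r-d$. Thus $\dim(Z\cap\fY)\leq r$. Consequently, $Z$ is the closure of $\bbT Z_1$, where $Z_1$ is its fiber at $t=1$.

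The set $Z_1$ is the support of the Verma module $M=\C[y]\otimes E$ over $H/(t-1)$. The image of the center in $\End(M)$ is finite over $\C[y]^W$. It is non-negatively graded by $\bbS$, with only scalars in degree zero. Hence the restriction of $\widetilde\sL$ to its spectrum is free on a generator of some degree $d$. We claim that $d=m\omega(E)$.

Let $\Omega\subset\mathrm{Spec}\,\C[y]^W$ be the open set of orbits with stabilizer of order at most two. By the completion isomorphisms of \cite[Theorem~3.2]{BE}, see also \cite{Be}, the fiber of $\widetilde\fY$ at $t=1$ is, over $\Omega$, formally a product of a smooth variety and a surface. Its singularities have codimension at least four, so it is smooth there. Thus $e_-M=\widetilde\sL_1\otimes eM$ over $\Omega$.

For a line bundle $\mathscr M$, the quotient $\det(\mathscr M\otimes eM)\otimes\det(eM)^{-1}$ of determinants over $\C[y]^W$ is multiplicative in $\mathscr M$. The complement of $\Omega$ has codimension at least two. Therefore
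\[
d\dim E=m\big(\deg\det(e_-M)-\deg\det(eM)\big).
\]
By the standard formula for fake degrees, the degrees of the free generators of $eM=(\C[y]\otimes E)^W$ add up to $\frac12\sum_s(\dim E-\mathrm{tr}(s,E))$. For $e_-M$, replace $E$ by $E\otimes\sgn$. The claim follows.

Let $f$ be a $\bbT$-homogeneous section of $\widetilde\sL^k$ which does not vanish identically on $Z\cap\fY$. Then it does not vanish identically on $Z_1$, so its $\bbS$-degree is at least $km\omega(E)$. This is the required inequality.

Two such sections $f$ and $f'$ of degree exactly $km\omega(E)$ are proportional on $Z_1$. By homogeneity, after possibly swapping them, $f=ct^if'$ on $Z$, with $c\in\C$ and $i\geq0$. So they are linearly dependent on $Z\cap\fY$. Distinct fixed points of the same weight are separated by sections of that weight, for large $k$. This proves uniqueness.
\end{proof}

\begin{corollary}\label{cor-tri}
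The $\bbS$-fixed points of $\fX$ are finite in number, and hence fixed by $\bbT$. Let $M$ be a $\bbT$-equivariant complex supported at such a point $p$. Then $M$ is an iterated extension of shifts and twists of modules $\Delta(E)$ with $\omega(E)\geq\wt(p)$. Moreover, $\Hom^*(\Delta(E),M)=0$ if $\omega(E)>\wt(p)$.
\end{corollary}

\begin{proof}
Let $M\neq0$ be supported at $p$ and equivariant for $\bbS$ or $\bbT$. Represent it by a bounded complex of finite dimensional graded modules. Let $K$ be its Koszul complex with respect to $y$. Then $M$ has the usual resolution $\C[y]\otimes K$. Filter it by the $\bbS$-degree of $K$. The subquotients are sums of shifts of $\Delta(E)$, where $E$ runs through the constituents of $H^*(K)$.

By self-duality of the Koszul complex, such an $E$ satisfies $\Hom^*(\Delta^-(E\otimes\sgn),M)\neq0$. Proposition~\ref{prop-tri}\eqref{tri.2} gives $\omega(E)\geq\wt(p)$. The vanishing statement follows from Proposition~\ref{prop-tri}\eqref{tri.1}.

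Since $\End(M)\neq0$, we conclude that $p$ lies in the support of some $\Delta(E)$ with $\omega(E)=\wt(p)$. Each $E$ accounts for at most one $p$, which proves finiteness.
\end{proof}

\subsection{Supports of dg modules}\label{s5.3}

We now define supports for objects of $\cE$. The arguments with Koszul objects are standard, cf.\ \cite{BIK}.

A $\bbG$-equivariant complex $M$ of $\Lambda$-modules gives a dg module $\Tot M$, by adding twice the $y$-degree to the cohomological degree. The space $\Hom^*(\Tot M,\Tot M')$ is the $\Hom^*$ of the underlying non-equivariant complexes.

For a $\bbG$-equivariant perfect complex $\mathscr K$ on $\fY$, consider the complex of bimodules $R\Gamma(\mathscr K\otimes\sA)$. By the derived equivalence, this assignment is exact and monoidal. Applying $\Tot$, we get an action $M\mapsto\mathscr K\otimes M$ on $\cE=\thick(\C W)$.

For $M,M'\in\cE$, the space
\[
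\mathsf H(M,M')=\bigoplus_{k\geq0}\Hom^*(M,\sL^k\otimes M')
\]
is a module over $\bigoplus_kA_{mk}$. It is finitely generated. For $M=M'=\C W$, this is Serre's theorem on $\fX$, and the general case follows by d\'evissage. Define $\supp M$ as the support of $\mathsf H(M,M)$ in $\fX$. It is a closed $\bbG$-stable subset of $\fZ$, and agrees with the previous notion for equivariant complexes.

A $\bbG$-homogeneous section of $\sL^k$, with $k>0$, vanishes on $\supp M$ if and only if it acts nilpotently on $M$. For a closed $\bbG$-stable $Z\subset\fZ$, the objects with support in $Z$ thus form a thick subcategory $\cE(Z)$.

\begin{lemma}\label{lem-supp}
Let $Z,Z'\subset\fZ$ be closed and $\bbG$-stable.
\begin{enumerate}[$($i$)$]
\item\label{supp.1} We have $\cE(\varnothing)=0$ and $\cE(Z\cup Z')=\thick(\cE(Z),\cE(Z'))$.
\item\label{supp.2} Any morphism from $\cE(Z)$ to $\cE(Z')$ factors through $\cE(Z\cap Z')$.
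\item\label{supp.3} Some object has support exactly $Z$. If $Z$ is $\bbT$-stable, then $\cE(Z)$ is generated by the $\Tot M$, for $\bbT$-equivariant $M$ supported in $Z$.
\item\label{supp.4} An object $M$ is orthogonal to $\cE(Z)$ if and only if $Z\cap\supp M=\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut out $Z$ by homogeneous sections $a_i$ of positive powers of $\sL$, and let $\Kos_Z$ be their Koszul complex. We have
\begin{equation}\label{eq2}
\supp(\Kos_Z\otimes M)=Z\cap\supp M.
\end{equation}
Indeed, the inclusion $\subset$ is clear. For the converse, $\mathsf H(M,M')/a\mathsf H(M,M')$ embeds, in large degrees, into $\mathsf H(M,\mathrm{Cone}(a)\otimes M')$. Now apply Nakayama's lemma to one $a_i$ at a time.

If $M\in\cE(Z)$, replace the $a_i$ by powers acting as zero on $M$. Then $M\to\Kos_Z\otimes M$ is a split monomorphism. Since $\Kos_\varnothing$ is acyclic, $\cE(\varnothing)=0$. Also, a morphism $M\to M'$, with $M'\in\cE(Z')$, factors through a suitable $\Kos_{Z'}\otimes M$. This proves \eqref{supp.2}.

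If sections $b_j$ cut out $Z'$, then the $a_ib_j$ cut out $Z\cup Z'$. Their Koszul complex is an iterated extension of twists of Koszul complexes, obtained by choosing one factor from each product. Every such choice contains all $a_i$ or all $b_j$. This proves \eqref{supp.1}.

The support of $\C W$ is $\fZ$, since $\C W$ maps non-trivially to any simple $\sA$-module supported over the origin. So $\Kos_Z\otimes\C W$ has support $Z$. These objects, for varying powers of the $a_i$, generate $\cE(Z)$. This proves \eqref{supp.3}.

If $M$ is orthogonal to $\cE(Z)$, then $\End(\Kos_Z\otimes M)=\Hom(\Kos_Z^\vee\otimes\Kos_Z\otimes M,M)=0$, so \eqref{eq2} applies. The converse follows from \eqref{supp.2}.
\end{proof}

\section{Cells and fixed points}\label{s6}

\subsection{The cell of a fixed point}\label{s6.1}

Set $\cD[\cJ]=\cD^{\geq\cJ}\cap\cD_{\leq\cJ}$ and $\cE[\cJ]=\cE^{\geq\cJ}\cap\cE_{\leq\cJ}$.

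\begin{proposition}\label{prop-cell}
For each fixed point $p$, there is a unique cell $\cJ(p)$ such that $\cE(p)\subset\cE[\cJ(p)]$. We have $\omega(\cJ(p))=\wt(p)$.
\end{proposition}

\begin{proof}
Let $\Sigma=\{\cJ:\omega(\cJ)\geq\wt(p)\}$ and $U=\{\cJ:\omega(\cJ)\leq\wt(p)\}$. By Corollary~\ref{cor-tri}, Lemma~\ref{lem-supp}\eqref{supp.3} and Proposition~\ref{prop-adj}, we have $\cE(p)\subset\cE^U\cap\cE_\Sigma$. If $\theta_uL_w\neq0$, with $u\in U$ and $w\in\Sigma$, then $u$ and $w$ lie in one cell, because $\omega$ is strictly decreasing. Thus \eqref{eq1} and Proposition~\ref{prop-adj} give an orthogonal decomposition
\[
\cE^U\cap\cE_\Sigma=\bigoplus_{\omega(\cJ)=\wt(p)}\cE[\cJ].
\]

Let $M$ be an indecomposable $\bbT$-equivariant complex supported at $p$. Then $\End(\Tot M)$ is a finite dimensional $\mathbb Z^2$-graded algebra with local degree zero part, so it is local. Hence $\Tot M$ lies in one summand. It remains to show that this summand is independent of $M$.

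Let $q\in\pi^{-1}(p)$ be fixed by $\bbT$. The completion of $\sA$ at $q$ has local center. So its simple modules, which admit equivariant structures, are linked by extensions and lie in a single summand.

The supports of the indecomposable equivariant summands of $\sA|_{\pi^{-1}(p)}$ cover the connected variety $\pi^{-1}(p)$. If two of them meet, they share a fixed point, and both modules have simple quotients there. Therefore all $q$ give the same summand. Finally, every $M$ maps non-trivially to a shift of a simple module at some such $q$.
\end{proof}

\subsection{The two filtrations}\label{s6.2}

Set
\[
Z_\Sigma=\bigcup_{w\in\Sigma}\supp\sR L_w,\qquad Z^U=\bigcup_{u\in U}\supp\sR P_u .
\]

\begin{proposition}\label{prop-filt}
The sets $Z_\Sigma$ and $Z^U$ are $\bbT$-stable and have the following properties.
\begin{enumerate}[$($i$)$]
\item\label{filt.1} A fixed point $p$ lies in $Z_\Sigma$, respectively $Z^U$, if and only if $\cJ(p)$ lies in $\Sigma$, respectively $U$.
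\item\label{filt.2} We have $\cE_\Sigma=\cE(Z_\Sigma)$ and $\cE^U=\cE(Z^U)$.
\item\label{filt.3} Let $U$ and $\Sigma$ be complementary. A closed $\bbG$-stable subset of $\fZ$ is contained in one of $Z^U$ and $Z_\Sigma$ if and only if it is disjoint from the other.
\item\label{filt.4} The set $Z^{\geq\cJ}\cap Z_{\leq\cJ}$ consists of the fixed points $p$ with $\cJ(p)=\cJ$. Hence $\cE[\cJ]$ is the direct sum of the corresponding $\cE(p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop-adj}\eqref{adj.2}, the two sets are the unions of the supports of all objects of $\cE_\Sigma$ and $\cE^U$. By parts \eqref{adj.3} and \eqref{adj.4} of that proposition, these categories are stable under the automorphisms of $\Lambda$ given by $\bbT$. So the sets are $\bbT$-stable. Claim~\eqref{filt.1} follows from Proposition~\ref{prop-cell} and Lemma~\ref{lem-supp}\eqref{supp.4}.

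For complementary $U$ and $\Sigma$, the projective variety $Z^U\cap Z_\Sigma$ has no fixed points, so it is empty. If $Z$ is disjoint from $Z^U$, then $\cE(Z)$ is orthogonal to $\cE^U$. Thus $\cE(Z)\subset\cE_\Sigma$ and $Z\subset Z_\Sigma$. The same holds with the roles swapped. This proves \eqref{filt.2} and \eqref{filt.3}.

All fixed points of $Z^{\geq\cJ}\cap Z_{\leq\cJ}$ have weight $\omega(\cJ)$, whereas the two limits of a non-trivial $\bbS$-orbit have different weights. This proves \eqref{filt.4}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}\label{s6.3}

We show that $p\mapsto\cJ(p)$ is bijective, and define $\cJ\mapsto p_{\cJ}$ as its inverse.

The category $\cD[\cJ]$ is non-zero and $\cS$-stable. As the $\theta_wL_{w_0}$ generate $\cD$, some $X\in\cD[\cJ]$ satisfies $\Hom^*(L_{w_0},X)\neq0$. Then $\sR X\neq0$, by Proposition~\ref{prop-adj}\eqref{adj.1}. Thus $\cE[\cJ]\neq0$, which gives surjectivity. For injectivity, we need a lemma.

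\begin{lemma}\label{lem-delta}
For every fixed point $p$, we have $\Hom^*(\delta,\cE(p))\neq0$.
\end{lemma}

\begin{proof}
Up to shift, $\Hom^*(\delta,\mathcal G)=\End^*(\mathbf 1)$ is free of rank one over $\C[y]$. The group $W$ acts on its generator by a linear character $\varepsilon$. Resolve an irreducible $E$ by the Koszul complex in $y$, whose terms are of the form $\Delta(-)$, and apply $\Hom^*(\delta,-)$. The first page of the spectral sequence is an isotypic part of a Koszul complex over $\C[y]$. Hence $\Hom^*(\delta,E)=\Hom_W(\varepsilon,E)$, up to a fixed shift.

At a $\bbT$-fixed point of $\pi^{-1}(p)$, choose an equivariant simple $\sA$-module $M$ with $e_\varepsilon M\neq0$. Then $\Tot M$ is filtered by even shifts of irreducible representations of $W$. So the Euler characteristic of $\Hom^*(\delta,\Tot M)$ is $\pm\dim e_\varepsilon M\neq0$.
\end{proof}

Fix $w\in\cJ$. The coevaluation $\mathbf 1\to\IC_w*\IC_w^\vee$ is adjoint to a morphism $\delta\to\ch(\IC_w*\IC_w^\vee)$. By (C1), its components have the form $f:\delta\to S[i]$, with $S$ a character sheaf and $\cJ(S)\leq\cJ$. The identity of $\IC_w$ is therefore a sum of morphisms factoring through the various $\hc(f)*\IC_w$. As $\End(\IC_w)=\C$, one of the $\hc(f)*\IC_w$ is a split monomorphism. Fix this $f$ and $S$.

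By (C3), the natural transformation
\[
\eta_X=X*\hc(f):X\longrightarrow X*\hc(S)[i]
\]
is a split monomorphism for $X=L_v$, whenever $v\leq\cJ$. Let $Y\to\mathbf 1$ be the fiber of $\hc(f)$. Then $L_v*Y\to L_v$ is zero. By d\'evissage, for each $X\in\cD_{\leq\cJ}$, the morphism $X*Y^{*k}\to X$ is zero for large $k$. Right convolution preserves each $\cD_\Sigma$ and, by adjunction, each $\cD^U$. So it preserves $\cD[\cJ]$.

Let $\cJ(p)=\cJ$, and suppose that $\Hom^*(S,\cE(p))=0$. For $X\in\cD[\cJ]$, let $(\sR X)_p$ be the component of $\sR X$ in $\cE(p)$, and set $h(X)=\Hom^*(\delta,(\sR X)_p)$. This cohomological functor is a summand of $\Hom^*(L_{w_0},X)$.

For any $g:L_{w_0}\to X$, the morphism $\eta_Xg$ factors through $\eta_{L_{w_0}}=\mathrm{For}(\hc(f))$. Its adjoint thus factors through $S[i]$ and has zero component at $p$. Hence $h(\eta_X)=0$, so $h(X*Y)\to h(X)$ is surjective for all $X$. Iterating, we get $h=0$. Since $\sR\cD[\cJ]$ generates $\cE[\cJ]$, this contradicts Lemma~\ref{lem-delta}.

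Therefore $\Hom^*(S,\cE(p))\neq0$. By (C4), we have $S=\Delta(E)$ for some $E\leq\cJ$, and $p$ lies in the support of $\Delta(E)$. Proposition~\ref{prop-tri}\eqref{tri.1} gives
\[
\omega(\cJ)\leq\omega(E)\leq\wt(p)=\omega(\cJ),
\]
and then shows that $E$ determines $p$. As $S$ was chosen independently of $p$, the proof is complete.\qed

\subsection{Orbits}\label{s6.4}

\begin{lemma}\label{lem-orbit}
Let $q\in\fZ$ not be fixed by $\bbT$. There are cells $\cI<\cJ$ such that both $\bbG q$ and $\bbS q$ have the limits $p_{\cI}$ and $p_{\cJ}$. Moreover, $q\in Z^U$ if and only if $\cI\in U$, and $q\in Z_\Sigma$ if and only if $\cJ\in\Sigma$.
\end{lemma}

\begin{proof}
First let $q'\in\fZ$ be fixed by $\bbG$, and take $\cJ$ minimal with $q'\in Z_{\leq\cJ}$. If $q'\notin Z^{\geq\cJ}$, then $\cE(q')\subset\cE_{\not\geq\cJ}\cap\cE_{\leq\cJ}=\cE_{<\cJ}$, contradicting minimality. Thus $q'=p_{\cJ}$.

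It follows that the closure $C$ of $\bbG q$ is a curve whose two limit points are fixed by $\bbT$. By Proposition~\ref{prop-filt}\eqref{filt.3}, it lies in $Z_\Sigma$, or in $Z^U$, if and only if both limit points do. Now $C$ is irreducible and $Z_\Sigma=\bigcup_{\cJ\in\Sigma}Z_{\leq\cJ}$. Taking $\Sigma$ generated by the cells of the two limits, we see that these cells are comparable. They are distinct by Proposition~\ref{prop-filt}\eqref{filt.4}. Call them $\cI<\cJ$.

It remains to find the $\bbS$-limits of $q$. They lie in $Z^{\geq\cI}\cap Z_{\leq\cJ}$. Their weights are the extreme values of $d/k$, over the elements of $A_k$ of degree $d$ which do not vanish at $q$. A $\bbT$-homogeneous section which is non-zero at $p_{\cI}$ or $p_{\cJ}$ is non-zero at $q$. As $\omega$ is strictly decreasing, the limits must be $p_{\cI}$ and $p_{\cJ}$.
\end{proof}

\section{Discrete extensions for the $2$-category $\cS$}\label{s7}

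We now prove Theorem~\ref{thm2}, using the criterion of Proposition~\ref{prop-edge}. For any $U$ and $\Sigma$, we have $\thick(\cE^U,\cE_\Sigma)=\cE(Z^U\cup Z_\Sigma)$. By Proposition~\ref{prop-adj}, the functors $\sF$ and $\sR$ therefore induce an adjoint pair between the Verdier quotients
\begin{equation}\label{eq3}
\cE/\cE(Z^U\cup Z_\Sigma)\qquad\text{and}\qquad\cD/\thick(\cD^U,\cD_\Sigma).
\end{equation}

\subsection{An orbit gives an edge}\label{s7.1}

Let $\cI<\cJ$ and let $q$ have the limits $p_{\cI}$ and $p_{\cJ}$. Let $C$ be the closure of $\bbG q$, and choose $M\in\cE$ with support $C$. By Lemma~\ref{lem-orbit},
\[
X:=\sF M\in\cD^{\geq\cI}\cap\cD_{\leq\cJ}.
\]
Set $Z=Z^{\geq\cJ}\cup Z_{\not\geq\cJ}$. The same lemma gives
\begin{equation}\label{eq4}
C\cap Z=C\cap(Z\cup Z^{\not\leq\cI})=\{p_{\cI},p_{\cJ}\}.
\end{equation}
In particular, $M\neq0$ in $\cE/\cE(Z)$. As $\sR\cD$ generates $\cE$, the adjunction \eqref{eq3} gives $X\notin\cN_{\cJ}$.

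Let $M'\in\cE^{\not\leq\cI}$. A morphism $M\to M'$ in $\cE/\cE(Z)$ is represented by a diagram $M\to M''\leftarrow M'$, where $\supp M''\subset Z\cup Z^{\not\leq\cI}$. By \eqref{eq4} and Lemma~\ref{lem-supp}\eqref{supp.2}, it is zero. By adjunction, there are no non-zero morphisms from $X$ to $\cD^{\not\leq\cI}$ in $\cD/\cN_{\cJ}$. For $u\not\leq\cI$, we thus have
\[
\End(\theta_uX)=\Hom(X,\theta_{u^{-1}}\theta_uX)=0
\]
in this quotient. That is, $\theta_uX\in\cN_{\cJ}$.

By Lemma~\ref{lem-psi}, there are $\bK$ and $L$ such that $Y=\Psi_L(X)$ is non-zero in $\St(\bK)$, and $\theta_uY=0$ for all $u\not\leq\cI$. We also have $Y\in\thick(\theta_v\St(\bK):v\geq\cI)$. Since $\End(Y)\neq0$, adjunction gives $\theta_vY\neq0$ for some $v\geq\cI$, necessarily with $v\in\cI$. So $Y$ has apex $\cI$, and conditions \eqref{thm2.a} and \eqref{thm2.b} follow.

\subsection{An edge gives an orbit}\label{s7.2}

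Let $Y\in\St(\bK)$ have apex $\cI$, so that $\cI<\cJ$. Suppose that no orbit joins $p_{\cI}$ and $p_{\cJ}$. By Lemma~\ref{lem-orbit},
\[
Z^{\geq\cI}\cap Z_{\leq\cJ}\subset Z^{\not\leq\cI}\cup Z_{\not\geq\cJ}.
\]
Set $\cN=\thick(\cD^{\not\leq\cI},\cD_{\not\geq\cJ})$ and let $X\in\cD^{\geq\cI}\cap\cD_{\leq\cJ}$. Then $\sR X$ vanishes in the corresponding quotient \eqref{eq3}. By adjunction and Proposition~\ref{prop-adj}\eqref{adj.1}, we get $\Hom^*(L_{w_0},X)=0$ in $\cD/\cN$. This applies to every $\theta_wX$ as well. As the $\theta_wL_{w_0}$ generate $\cD$, we conclude that $X\in\cN$.

Take $X=\theta_vQ$, where $v\in\cI$ and $Q$ is as in Subsection~\ref{s3.2}. Lemma~\ref{lem-psi} shows that, for every simple $L\in\overline\bK$,
\[
\theta_vL\in\thick(\theta_u\St(\bK):u\not\leq\cI).
\]
The same then holds with any object of $\St(\bK)$ in place of $L$. The category on the right has no non-zero morphisms to $Y$, by adjunction. Hence $\End(\theta_vY)=\Hom(\theta_{v^{-1}}\theta_vY,Y)=0$ for all $v\in\cI$. This contradiction completes the proof of Theorem~\ref{thm2}.\qed

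\section{Further results and examples}\label{s8}

We call a pair of cells $(\cI,\cJ)$ an {\em edge} if the conditions of Theorem~\ref{thm2} hold.

\subsection{Hidden discrete extensions}\label{s8.1}

\begin{corollary}
For every non-trivial Weyl group, the minimal and the maximal cell form an edge.
\end{corollary}

\begin{proof}
Identify $\mathfrak h$ with $\mathfrak h^*$, and let $D$ be the product of the positive roots. On the diagonal $x=y$, every element of $A_k$ restricts to a multiple of $D^k$. So the diagonal lifts to a morphism $\mathfrak h\to\fX$, on whose image neither $D(x)\in A_1$ nor $D(y)\in A_1$ vanishes. These sections have degrees $-\mathbf a(w_0)$ and $\mathbf a(w_0)$. The limits of the image of $0$ are therefore the two fixed points of extreme weight.
\end{proof}

\subsection{Duality}\label{s8.2}

\begin{corollary}
The pair $(\cI,\cJ)$ is an edge if and only if $(w_0\cJ,w_0\cI)$ is.
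\end{corollary}

\begin{proof}
Let $\sigma$ swap $x$ and $y$. It acts on $\fX$ and permutes the $\bbS$-orbits. So it suffices to show that $\sigma p_{\cJ}=p_{w_0\cJ}$. As $\sigma$ preserves each exceptional divisor, it lifts to $\fY$. It lifts to $\sA$ by the description in Subsection~\ref{s5.1}.

Let $M\neq0$ be equivariant and supported at $p_{\cJ}$. By Proposition~\ref{prop-adj}\eqref{adj.3}, we have $\Hom^*(\Delta(E),M)\neq0$ for some $E\leq\cJ$. Proposition~\ref{prop-tri} forces $E\in\cJ$. Thus $\Hom^*(\Delta^-(E),\sigma M)\neq0$. But $\Hom^*(\Delta^-(E),\Delta(E'))\neq0$ only for $E'=E\otimes\sgn$. Hence $w_0\cJ\leq\cJ(\sigma p_{\cJ})$. The function $\omega$ takes the same value on both cells, so they coincide.
\end{proof}

\subsection{Discrete extensions and the two-sided order}\label{s8.3}

\begin{corollary}
If $\cJ$ covers $\cI$, then $(\cI,\cJ)$ is an edge. Hence the $\bbS$-orbits in $\fZ$ generate the two-sided Kazhdan-Lusztig order.
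\end{corollary}

\begin{proof}
Let $\bK$ be a cell $2$-representation with apex $\cJ$. Choose $v\in\cI$ and a simple $L\in\overline\bK$ with $Y=\theta_vL\neq0$. The graded composition multiplicities of $Y$ are Kazhdan-Lusztig structure constants. They are symmetric Laurent polynomials of degree less than $\mathbf a(\cJ)$, by property P8 of \cite[Chapters~14 and~15]{Lu2}. Indecomposable projective objects have graded length $2\mathbf a(\cJ)$, see \cite{MMMTZ}. So $Y\neq0$ in $\St(\bK)$, and $\theta_{v^{-1}}Y\neq0$ by adjunction.

For $u\not\leq\cI$, all summands of $\theta_u\theta_v$ lie strictly above $\cI$. They are not strictly below $\cJ$, so they annihilate $\St(\bK)$. Thus $Y$ has apex $\cI$. The last claim follows from Theorem~\ref{thm2} and Lemma~\ref{lem-orbit}.
\end{proof}

\begin{example}
{\rm
Comparable cells need not form an edge. For $W=S_4$, the five cells form a chain, with weights $6,2,0,-2,-6$. Here $\fZ$ is the punctual Hilbert scheme, and the maximal cell gives the ideal $(x^4,y)\subset\C[x,y]$. The other points having this limit are the ideals $(x^4,y-f(x))$, where $f$ has order $1$, $2$ or $3$. Their second limits are $(x,y^4)$, $(x^2,y^2)$ and $(x^3,xy,y^2)$, of weights $6$, $0$ and $-2$. So the cell of the simple reflections is the only lower cell which does not form an edge with the maximal cell.
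}
\end{example}

\end{document}
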